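\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, total={6in, 8.6in}]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\del}{\partial}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\nh}{\nabla^{\mathsf h}}
\newcommand{\nv}{\nabla^{\mathsf v}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
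\newtheorem{notation}[thm]{Notation}
\newtheorem*{rmk}{Remark}

\title{Filling volume minimality of $1/16$-pinched metrics in high dimensions and of metrics $C^2$-close to a negatively curved symmetric metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Y. Ruan proved that a region in a negatively curved symmetric space stays a strict minimal filling under perturbations of the metric that are small in some $C^r$-norm, the smallness depending on the region. We show that in all sufficiently large dimensions no symmetric metric is needed: every compact region in a complete simply connected manifold with sectional curvature in $[-16,-1]$ is a strict minimal filling. In all dimensions, we show that Ruan's theorem holds in a $C^2$-neighborhood of the symmetric metric of the whole space, whose size depends neither on the region nor on the dimension.
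\end{abstract}

\tableofcontents

\section{Introduction}\label{s1}

\subsection{Boundary rigidity and filling minimality}

All Riemannian metrics in this paper are smooth. A \emph{region} is a compact connected submanifold of full dimension with smooth boundary. We write $d_D$ for the length metric of a Riemannian manifold $D$.

\begin{dfn}[Filling minimality and boundary rigidity]
A compact Riemannian manifold $D$ is a \emph{strict minimal filling} if every compact Riemannian manifold $N$ with $\del N=\del D$ and
$$d_N(p,q)\geq d_D(p,q),\quad\forall p,q\in\del D,$$
satisfies $\vol(N)\geq\vol(D)$, with equality only if there is an isometry $N\to D$ fixing the boundary. It is \emph{boundary rigid} if such an isometry exists whenever $d_N=d_D$ on $\del D\times\del D$.
\end{dfn}

The competitor $N$ may have any topology and need not be orientable. The study of fillings goes back to Gromov \cite{Gromov}. Call $D$ \emph{simple} if its boundary is strictly convex and any two of its points are joined by a unique geodesic, free of conjugate points. Michel \cite{Michel} conjectured that simple manifolds are boundary rigid. This is known for surfaces (Pestov and Uhlmann \cite{PU}) and in non-positive curvature, among other cases (Stefanov, Uhlmann and Vasy \cite{SUV}). The following conjecture is stronger.

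\begin{conj}[Burago--Ivanov, \cite{BI1,BI2}]\label{conj}
Simple manifolds are strict minimal fillings.
\end{conj}

Ivanov proved the volume inequality when $N$ is a two-dimensional disc \cite{Iv1}, and when the metric of $N$ is close to that of $D$ \cite{Iv2}. The results that allow arbitrary competitors are mostly perturbative. Burago and Ivanov treated metrics $C^2$-close to a flat one \cite{BI1} and metrics close to a real hyperbolic one \cite{BI2}; they remark that $C^3$-closeness suffices in the second case. Hershko, Soldevilla Estrada and Song \cite{HSS} recently treated thin neighborhoods of submanifolds of simple manifolds, with orientable competitors. The work closest to ours is Ruan's theorem \cite[Theorem 1.5]{Ruan}, which builds on \cite{BI2} and on the barycenter method of Besson, Courtois and Gallot \cite{BCG}. It says that for each region $D$ in a complex, quaternionic or Cayley hyperbolic space, all metrics in some $C^r$-neighborhood of the symmetric metric make $D$ a strict minimal filling. The number $r$ is not specified, and the neighborhood depends on the diameter of $D$ and on the dimension.

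\subsection{Statements of main results}

Let $\KK$ be the real numbers, the complex numbers, the quaternions or the octonions, and let $d=\dim_\RR\KK$. We denote by $(\KK\mathbf H^m,g_0)$, $m\geq2$, the hyperbolic space over $\KK$ (with $m=2$ if $d=8$), scaled so that its largest sectional curvature is $-1$. Its curvature then lies in $[-4,-1]$. In high dimensions a much weaker bound on the curvature is all that is needed.

\begin{thm}\label{thmA}
There is an integer $n_0$ with the following property. Let $M$ be a complete simply connected Riemannian manifold of dimension $n\geq n_0$ whose sectional curvature satisfies
$$-16\leq K\leq-1.$$
Then every region $D\subset M$ is a strict minimal filling.
\end{thm}

Nothing is assumed about derivatives of the curvature, or about the size or convexity of $D$. The second theorem covers all dimensions. For a tensor field $k$ on $\KK\mathbf H^m$ put $\|k\|_{C^2}=\sup\sum_{j\leq2}\|\nabla^jk\|$, where $\nabla$ is the connection of $g_0$ and $\|\cdot\|$ is the norm of a multilinear form.

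\begin{thm}\label{thmB}
There is an absolute constant $\epsilon_0>0$ such that, for every $\KK\mathbf H^m$ and every metric $g$ on it with $\|g-g_0\|_{C^2}\leq\epsilon_0$, every region in $(\KK\mathbf H^m,g)$ is a strict minimal filling.
\end{thm}

A smooth tensor field on a region $D$ extends smoothly to the whole space with its $C^2$-norm increased by at most a factor depending on $D$. Hence Ruan's theorem, as stated for metrics given only on $D$, holds with $r=2$.

\begin{cor}\label{corC}
The regions in Theorems \ref{thmA} and \ref{thmB} are boundary rigid.
\end{cor}

For strictly convex regions the corollary is contained in \cite{PU,SUV}.

\begin{rmk}
One would like to have Conjecture \ref{conj} for all negatively curved metrics in all dimensions. We do not prove this, and we do not compute $n_0$ or $\epsilon_0$. The particular value $16$ matters only in Lemma \ref{nested}, and we do not claim that it is optimal.
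\end{rmk}

\subsection{Plan of the proof}

As in \cite{BI1,BI2,Ruan}, we extend many $1$-Lipschitz functions from $\del D$ to $N$ and assemble them into a map $N\to M$ with Jacobian at most $1$.
\begin{enumerate}
\item[(1).] Section \ref{s2} deduces the theorems from the existence of such a map. Section \ref{s3} describes the extension operator and the calculus of Lipschitz functions that we need.
\item[(2).] Section \ref{s4} introduces the functions to be extended. They are signed distances to hypersurfaces through a point $x$, with a unit normal $v$ and a bending parameter $t$. The first derivatives in $(x,v,t)$ are controlled by curvature bounds alone, and no visual density has to be differentiated.
\item[(3).] In Section \ref{s5} we average over $v$ and $t$ to obtain, for each $p\in N$, a vector field $V(\cdot,p)$ on $M$. Its zero is an analogue of the Steiner point of a convex body. The derivative in $t$ gives an ``excess'' $\sigma$ which bounds all error terms. We show that at most one zero has small excess, and we make no claim about the other zeros.
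\item[(4).] Section \ref{s6} compresses the resulting map to a single point by the time $\sigma$ reaches $O(n^{-1/2})$. This combines the compression trick of \cite[Section 7]{BI2} with the idea of Lawlor's vanishing calibrations \cite{Lawlor}, and completes the proof of Theorem \ref{thmA}.
\item[(5).] Section \ref{s7} treats almost symmetric metrics in a fixed dimension. We use the barycenter equation of \cite{BCG,BI2,Ruan}, after a sup-convolution in the direction variable. The sup-convolution produces a gain in the Jacobian which absorbs the perturbation.
\end{enumerate}

\section{Proof of the theorems}\label{s2}

From now on $M$ is complete, simply connected, of dimension $n$, and $-16\leq K\leq-1$. For $s\in\del_\infty M$ let $b_s$ be a Busemann function. It is of class $C^2$ \cite{HI}. For a unit vector $v=\nabla b_s(x)$ put $U(v)=\nabla^2b_s(x)$. Then $U(v)$ is continuous in $v$, vanishes on $v$, and has eigenvalues in $[1,4]$ on $v^\perp$. In $\KK\mathbf H^m$ this operator is
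$$U_0(v)=\id+\pi_v-2\,v\otimes v,$$
where $\pi_v$ is the orthogonal projection onto the $\KK$-line through $v$ (see \cite[Section 5]{Ruan}), and $v\otimes w$ denotes the map $\xi\mapsto\la w,\xi\ra v$. We say that $M$ is \emph{$\epsilon$-close to $\KK\mathbf H^m$} if every $T_xM$ can be identified isometrically with a tangent space of $\KK\mathbf H^m$ so that $\|U(v)-U_0(v)\|<\epsilon$ for all unit $v\in T_xM$.

\begin{prop}\label{key}
There are $n_0$ and numbers $\epsilon(n)>0$ such that the following holds. Assume that
\begin{center}
(a) $n\geq n_0$,\qquad or\qquad (b) $M$ is $\epsilon(n)$-close to some $\KK\mathbf H^m$.
\end{center}
Let $D\subset M$ be a region and let $N$ be a compact Riemannian manifold with $\del N=\del D$ and $d_N\geq d_M$ on $\del D\times\del D$. Then there are a continuous map $F:N\to M$ and an open set $G\subset N$ such that:
\begin{enumerate}
\item[(1).] $F$ is the identity on $\del N$, locally Lipschitz on $G$ and constant on $N\setminus G$;
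\item[(2).] $\Jac F\leq1$ almost everywhere on $G$;
\item[(3).] if $\Jac F=1$ almost everywhere on $G$, then $G$ is closed and $dF$ is a linear isometry almost everywhere on $G$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thmA}]
We show that $D$ is a strict minimal filling under either (a) or (b). Since $d_D\geq d_M$, the proposition applies to every competitor $N$. As $M$ is diffeomorphic to $\RR^n$, the map $F$ has degree $1$ modulo $2$ over the interior of $D$, so $F(N)\supset D$. By the area formula,
$$\vol(D)\leq\int_G\Jac F\leq\vol(G)\leq\vol(N).$$

Suppose that equality holds. By (3), $N\setminus G$ is an open null set, hence empty, and $F$ is $1$-Lipschitz. For measurable $A\subset N$ we have $\vol(D)\leq\vol(F(A)\cap D)+\vol(N\setminus A)$, so $\vol(F(A)\cap D)=\vol(A)$. Thus $F(N)=D$ and $F$ preserves volumes.

We conclude as in \cite[Lemma 9.1]{BI1}. Suppose $F(p)=F(q)$ with $p\neq q$. One of the two points is interior, so the $r$-balls about them have total volume at least $(3/2-o(1))\omega_nr^n$, where $\omega_n$ is the volume of the Euclidean unit ball. They are mapped into one $r$-ball, which is impossible. So $F$ is a homeomorphism. Comparing in the same way the balls of radius $r=d_N(p,q)/2$ about two nearby interior points gives $d_M(F(p),F(q))\geq(2^{1/n}-1-o(1))r$. Hence $F^{-1}$ is locally Lipschitz in the interior, with isometric differential almost everywhere. Therefore $F$ preserves lengths of interior curves, and it is an isometry.
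\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The connections and the curvature tensors of $g$ and $g_0$ differ by $O(\epsilon_0)$, with an absolute constant. After multiplying $g$ by a constant $1-O(\epsilon_0)$ we have $-16\leq K\leq-1$. Theorem \ref{thmA} settles $n\geq n_0$. It remains to check (b) in finitely many dimensions, so constants may now depend on $n$.

Let $\iota$ be the positive self-adjoint bundle isometry from $g$ to $g_0$. Along a $g$-geodesic with unit velocity $v$, put $U_1=\iota^{-1}U_0(\iota v)\iota$, and let $R_v$ be the Jacobi operator of $g$. The function $U_0$ is invariant under $g_0$-parallel transport, and $-U_0^2$ is the Jacobi operator of $g_0$. So $U_1'=O(\epsilon_0)$ and $U_1^2+R_v=O(\epsilon_0)$. By the Riccati equation $U'+U^2+R_v=0$, the difference $W=U-U_1$ satisfies
$$W'+UW+WU_1=O(\epsilon_0).$$
Both $U$ and $U_1$ vanish on $v$ and are at least $\id$ on $v^\perp$. Thus the Hilbert--Schmidt norm satisfies $|W|'\leq-2|W|+O(\epsilon_0)$. Since $W$ is bounded on the whole geodesic, $|W|=O(\epsilon_0)$.
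\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
As noted in \cite{BI2,Ruan}, regions in $M$ satisfy Croke's strong geodesic minimizing condition, so a manifold with the same boundary distances has the same volume \cite[Lemma 5.1]{Croke}. Now apply the equality case.
\end{proof}

\section{General setup and computations}\label{s3}

\begin{notation}
We fix $D$ and $N$ as in Proposition \ref{key}. Let $S_xM$ be the unit sphere in $T_xM$, with its uniform probability measure $dv$. For a function $u$ on the unit tangent bundle $SM$, we write $\nh u\in T_xM$ for the gradient in $x$ with $v$ kept parallel, and $\nv u$ for the gradient along $S_xM$. For a linear map, $|\cdot|$ is the Hilbert--Schmidt norm. A linear map $L$ on an $n$-dimensional space has Jacobian at most $(|L|^2/n)^{n/2}$, with equality only for multiples of isometries. The power series of the logarithm gives
\begin{equation}\label{logdet}
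\log\det(\id+B)\geq\tr B-|B|^2\quad\text{if }|B|\leq1/2.
\end{equation}
\end{notation}

Let $\Omega\subset M$ be a closed ball containing $D$. It is a geodesic space and satisfies the four-point hyperbolicity condition with an absolute constant $\delta>0$. Its injective hull is a space of $1$-Lipschitz functions on $\Omega$ with the supremum metric, which contains the functions $d_M(y,\cdot)$ for $y\in\Omega$. Every $1$-Lipschitz map into the hull from a subset of a metric space has a $1$-Lipschitz extension \cite[Section 3]{Lang}. Every element of the hull is within distance $\delta$ of some $d_M(y,\cdot)$ \cite[Proposition 1.3]{Lang}.

Extend $p\mapsto d_M(p,\cdot)$ from $\del N$ to a $1$-Lipschitz map $p\mapsto\Phi_p$ from $N$ to the hull. (If $N$ is disconnected, first truncate $d_N$ at the diameter of $\Omega$.) Choose $c_p\in\Omega$ with $|\Phi_p-d_M(c_p,\cdot)|\leq\delta$. For a $1$-Lipschitz function $f$ on $M$ define
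$$T_pf=\max_{y\in\Omega}\big(f(y)-\Phi_p(y)\big).$$
The operator $T_p$ is monotone and commutes with adding constants. The function $p\mapsto T_pf$ is $1$-Lipschitz, and
\begin{equation}\label{T}
T_pf=f(p)\ \text{ for }p\in\del N,\qquad |T_pf-f(c_p)|\leq\delta\ \text{ for }p\in N.
\end{equation}
Put $\rho(x,p)=T_p(d_M(x,\cdot))$. This function is continuous, convex in $x$, and within $\delta$ of $d_M(x,c_p)$.

Our vector fields will only be Lipschitz. The following standard lemma lets us use bounds that hold almost everywhere along curves and graphs.

\begin{lem}\label{chain}
Let $W$ be a locally Lipschitz section of a vector bundle $\mathcal V$ with a connection over a manifold $O$. Let $\cC\subset\mathrm{Hom}(TO,\mathcal V)$ be closed with convex fibers, and suppose $\nabla W\in\cC$ almost everywhere. If $\Gamma$ is a locally Lipschitz map from a manifold to $O$, then for almost every $q$ there is $\Lambda\in\cC_{\Gamma(q)}$ with $\nabla_q(W\circ\Gamma)=\Lambda\circ d_q\Gamma$.
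\end{lem}
\begin{proof}
Work in a local trivialization and absorb the continuous connection term into $\cC$. Let $W_j$ be mollifications of $W$. For every $z$ the sequence $d_zW_j$ is bounded, and its distance to $\cC_z$ tends to $0$ by closedness and convexity. The maps $W_j\circ\Gamma$ converge to $W\circ\Gamma$ weakly in $W^{1,2}_{\rm loc}$. By Mazur's lemma there are convex combinations $\widetilde W_j$ of $W_j,W_{j+1},\dots$ with $d(\widetilde W_j\circ\Gamma)\to d(W\circ\Gamma)$ almost everywhere. Take for $\Lambda$ a limit point of $d_{\Gamma(q)}\widetilde W_j$.
\end{proof}

\begin{lem}\label{implicit}
Let $V(x,p)\in T_xM$ be locally Lipschitz on $M\times N$, with $V(x_0,p_0)=0$. Suppose that for some $c>0$, almost everywhere near $(x_0,p_0)$, we have $\la\nabla_\xi V,\xi\ra\geq c|\xi|^2$ for all $\xi\in T_xM$. Then near $(x_0,p_0)$ the zero set of $V$ is the graph of a Lipschitz map $x=P(p)$.
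\end{lem}
\begin{proof}
By Lemma \ref{chain}, $\la V,\dot\gamma\ra$ increases at rate at least $c$ along unit speed geodesics $\gamma$ near $x_0$, for every $p$ near $p_0$. So $V(\cdot,p)$ points outward on a small sphere about $x_0$ and has exactly one zero $P(p)$ inside it. Moreover $c\,d_M(P(p),P(q))\leq|V(P(q),p)|\leq Cd_N(p,q)$.
\end{proof}

\section{The construction in a pinched manifold}\label{s4}

In Sections \ref{s4}--\ref{s6}, the letter $C$ denotes absolute constants. In particular they do not depend on $n$.

For $z\in M$ let $r=d_M(\cdot,z)$ and $\varphi_z=\cosh r$. By Hessian comparison, the eigenvalues of $\nabla^2r$ on $(\nabla r)^\perp$ lie between $\coth r$ and $4\coth4r$. The ratio of these two numbers is
\begin{equation}\label{k}
k(r)=\frac{1+6X+X^2}{1+X},\qquad X=\tanh^2r.
\end{equation}
Hence $\varphi_z\id\leq\nabla^2\varphi_z\leq k(r)\varphi_z\id$. Since $k-1\leq5X$ and $X\varphi_z\leq2(\varphi_z-1)$, we get
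\begin{equation}\label{hess}
\varphi_z\id\leq\nabla^2\varphi_z\leq\big(1+11(\varphi_z-1)\big)\id.
\end{equation}

\begin{dfn}
For $(x,v)\in SM$ and $|t|<1$ let
$$\Psi_{x,v,t}(z)=\la\nabla\varphi_z(x),v\ra+t\,(\varphi_z(x)-1).$$
Let $f_{x,v,t}$ be the signed distance to $\Sigma_{x,v,t}=\{\Psi_{x,v,t}=0\}$, with the same sign as $\Psi_{x,v,t}$. Define
$$u(x,v,t,p)=T_pf_{x,v,t}.$$
\end{dfn}

In real hyperbolic space, $\Sigma_{x,v,t}$ is an umbilic hypersurface through $x$ with normal $v$ and principal curvatures of size $|t|$.

The function $\Psi$ is smooth in all variables. Write $z=\exp_x(r\omega)$ with $|\omega|=1$, and $c=\la\omega,v\ra$. Then $\Psi=-c\sinh r+t(\cosh r-1)$. By Rauch's theorem, the part of $\nabla_z\Psi$ tangent to the sphere about $x$ has length $\lambda\sqrt{1-c^2}$, where
$$\frac1{\cosh r\cosh2r}=\frac{4\sinh r}{\sinh4r}\leq\lambda\leq1.$$
Since $(\del_r\Psi)^2+1-c^2=1+2t\Psi+\Psi^2$, we have $|\nabla_z\Psi|\leq1+|\Psi|$, and so
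\begin{equation}\label{flog}
|f_{x,v,t}|\geq\log(1+|\Psi_{x,v,t}|).
\end{equation}
On $\Sigma_{x,v,t}\setminus\{x\}$ we have $c=t\tanh(r/2)$ and $\del_r\Psi=c$, while $\nabla_z\Psi=-v$ at $z=x$. Therefore $\Sigma_{x,v,t}$ is a smooth hypersurface, and on it
\begin{equation}\label{mu}
1\leq\mu:=|\nabla_z\Psi|^{-1}\leq\cosh r\cosh2r.
\end{equation}

\begin{lem}\label{du}
The function $u$ is locally Lipschitz. Almost everywhere, $|d_pu|\leq1$, the derivative $E=\del_tu$ is non-negative, and
\begin{equation}\label{cone}
\la\nh u-v,v\ra\geq(1-t^2)E,\qquad|\nh u-v|\leq|t|\sqrt{2E}+20E.
\end{equation}
\end{lem}
\begin{proof}
Write $q=(x,v,t)$. Since $x\in\Sigma_q$, the points of $\Sigma_q$ nearest to a point $y\in\Omega$ stay in a compact set when $q$ does. By the implicit function theorem, $q\mapsto f_q(y)$ is locally Lipschitz, uniformly in $y\in\Omega$. So $u$ is locally Lipschitz, and it is $1$-Lipschitz in $p$.

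We first prove the remaining assertions for the function $f=f_q(y)$ with $y$ fixed. Let $q$ be a point of differentiability and $z\in\Sigma_q$ a nearest point to $y$. Then $d_qf=\mu\,d_q\Psi(z)$. This is clear if $y=z$. Otherwise, continue $z$ to a smooth family $z(q')\in\Sigma_{q'}$ and differentiate the inequality $|f_{q'}(y)|\leq d_M(y,z(q'))$, which is an equality at $q$. With $\varphi=\varphi_z(x)$ we obtain
$$E:=\del_tf=\mu(\varphi-1)\geq0,\qquad\nh f=\mu\big(\nabla^2\varphi_z\,v+t\nabla\varphi_z\big).$$
As $\la\nabla\varphi_z,v\ra=-t(\varphi-1)$, the lower bound in \eqref{hess} gives
$$\la\nh f,v\ra\geq\mu\big(\varphi-t^2(\varphi-1)\big)\geq1+(1-t^2)E.$$
By \eqref{mu}, $1-1/\mu\leq\log(\varphi(2\varphi^2-1))\leq5(\varphi-1)$, that is, $\mu-1\leq5E$. It follows that
$$\mu^2|\nabla\varphi_z|^2=E(E+2\mu)\leq2E+11E^2.$$
Together with \eqref{hess} this yields $|\nh f-v|\leq5E+11E+|t|\sqrt{2E}+4E$.

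Finally, $u$ is a locally uniform limit of maxima of finitely many functions $f_q(y_i)-\Phi_p(y_i)$. The differential of such a maximum agrees almost everywhere with that of one of the functions. The conditions $E\geq0$ and \eqref{cone} are closed and convex in $(\nh u,E)$, so they pass to weak limits.
\end{proof}

The next lemma says that hypersurfaces which are bent away from each other do not cross, however far the base point is moved.

\begin{lem}\label{nested}
Let $t_0=0.95$. Let $\gamma:[0,\ell]\to M$ be a unit speed geodesic from $x_0$ to $x_1$, and let $v$ be a parallel unit field along it with $\la v,\dot\gamma\ra\geq0$. Then
$$u(x_1,v,t_0,p)\geq u(x_0,v,-t_0,p),\quad\forall p\in N.$$
\end{lem}
\begin{proof}
We show that no $z$ satisfies $\Psi_{x_0,v,-t_0}(z)>0>\Psi_{x_1,v,t_0}(z)$. This implies $\{\Psi_{x_0,v,-t_0}\geq0\}\subset\{\Psi_{x_1,v,t_0}\geq0\}$, hence $f_{x_0,v,-t_0}\leq f_{x_1,v,t_0}$, and the lemma follows because $T_p$ is monotone.

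Suppose there is such a $z$. We may assume that it is not on the complete geodesic containing $\gamma$. Along $\gamma$ put $e=\dot\gamma$, $r=d_M(\cdot,z)$, $\nu=\nabla r$ and $\zeta=\la\nu,v\ra$. Then
\begin{equation}\label{cross}
\zeta(0)>t_0\tanh\frac{r(0)}2,\qquad\zeta(\ell)<-t_0\tanh\frac{r(\ell)}2.
\end{equation}
Choose $\tau$ with $\zeta(\tau)=0$. Reversing $\gamma$ and replacing $v$ by $-v$ preserves all the assumptions, so we may assume $r'(\tau)\geq0$. By convexity $r$ is non-decreasing on $[\tau,\ell]$.

Write $\nu=(\tanh y)\,e+(\sech y)\,w$ with a unit vector $w\perp e$. Then $y(\tau)\geq0$, because $r'=\tanh y$. The vector $\xi=(\sech y)\,e-(\tanh y)\,w$ is a unit vector orthogonal to $\nu$, and $e=(\tanh y)\,\nu+(\sech y)\,\xi$. The equation $\nu'=\nabla^2r\,(e)$ becomes
$$\nabla^2r\,(\xi)=y'\xi+w',\qquad w'\perp\xi.$$
In particular $y'>0$. If the eigenvalues of a positive operator $S$ have ratios at most $k$, then $|S\xi|^2\leq\frac{(k+1)^2}{4k}\la S\xi,\xi\ra^2$ by Kantorovich's inequality. So
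$$|w'|\leq\Theta(r)\,y',\qquad\Theta=\frac{k-1}{2\sqrt k},$$
with $k$ as in \eqref{k}. We have $\coth^2(r/2)=(1+\sqrt{1-X})^2/X\leq2(2-X)/X$. Therefore
$$\frac{\Theta(r)^2}{\tanh^2(r/2)}\leq\frac{X(5+X)^2(2-X)}{2(1+X)(1+6X+X^2)}\leq2.$$
The last inequality is equivalent to $4-22X+33X^2+12X^3+X^4\geq0$, which holds since $22^2<4\cdot4\cdot33$.

Now $\zeta\cosh y=\la v,e\ra\sinh y+\la v,w\ra$ and $\la v,e\ra\geq0$. On $[\tau,\ell]$ we thus have $(\zeta\cosh y)'\geq-\sqrt2\tanh(r(\ell)/2)\,y'$. Integrating and using $\max_y(y/\cosh y)=0.662\ldots<2/3$, we get
$$\zeta(\ell)\geq-\frac{2\sqrt2}3\tanh\frac{r(\ell)}2.$$
Since $2\sqrt2/3<0.95$, this contradicts \eqref{cross}.
\end{proof}

\section{Zeros with small excess}\label{s5}

Let $t_1=0.96$, and let $\kappa$ be the probability density on $[-t_1,t_1]$ proportional to $(t_1^2-t^2)^{100}$. Then
$$\int t^2\kappa\,dt=\frac{t_1^2}{203}<\frac1{200},\qquad|\kappa'|\leq C\sqrt\kappa,\qquad\cI:=\Big(\int\frac{\kappa'^2}\kappa\,dt\Big)^{1/2}<\infty.$$

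\begin{dfn}
For $(x,p)\in M\times N$ put
\begin{align*}
\bar u(x,v,p)&=\int u\,\kappa\,dt,&V(x,p)&=n\int_{S_xM}\bar u\,v\,dv,\\
H(x,v,p)&=\int E\,\kappa\,dt=-\int u\,\kappa'\,dt,&\sigma(x,p)&=n\int_{S_xM}H\,dv.
\end{align*}
We call $\sigma\geq0$ the \emph{excess} and $h=\sigma/(\cI\sqrt n)$ the \emph{height}.
\end{dfn}

All of these are locally Lipschitz. Since $f_{x,v,t}(x)=0$, \eqref{T} gives
\begin{equation}\label{ubound}
|u|\leq\rho+2\delta,\qquad V(p,p)=0\ \text{ and }\ \sigma(p,p)=0\ \text{ for }p\in\del N.
\end{equation}

\begin{lem}\label{bounded}
There is an absolute constant $R$ such that, for $n\geq32$, $\sigma(x,p)\leq1$ implies $\rho(x,p)<R$.
\end{lem}
\begin{proof}
Write $c_p=\exp_x(r\omega)$ with $|\omega|=1$. By \eqref{T},
$$H(x,v,p)\geq\kappa(1/2)\big(f_{x,v,1/2}(c_p)-f_{x,v,-1/2}(c_p)-2\delta\big).$$
The set of $v$ with $|\la\omega,v\ra|\leq1/4$ has measure at least $1-16/n\geq1/2$. On this set $\pm\Psi_{x,v,\pm1/2}(c_p)\geq\frac12(\cosh r-1)-\frac14\sinh r$, which tends to infinity with $r$. Since $H\geq0$ and $\int H\,dv\leq1$, \eqref{flog} bounds $r$.
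\end{proof}

Denote the partial derivatives of $V$ and $h$ by
$$A=\nabla_xV,\qquad L=d_pV,\qquad a=d_xh,\qquad l=d_ph.$$

\begin{lem}\label{derivatives}
There is an absolute constant $C_1$ such that almost everywhere on $\{\rho<R\}$:
\begin{enumerate}
\item[(1).] $|L|^2+|l|^2\leq n$;
\item[(2).] $\tr(A-\id)\geq\sigma/13$ and $|A-\id|\leq\sqrt\sigma/10+20\sigma$;
\item[(3).] $|a|\leq C_1\sqrt\sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
(1). The $n+1$ functions $\sqrt n\,v_1,\dots,\sqrt n\,v_n$ and $-\kappa'/(\cI\kappa)$ are orthonormal for the probability measure $\kappa\,dt\,dv$. The components of $(V,h)$ are $\sqrt n$ times the inner products of $u$ with these functions. By Bessel's inequality, $|L|^2+|l|^2\leq n\iint|d_pu|^2\kappa\,dt\,dv\leq n$.

(2). Since $n\int v\otimes v\,dv=\id$, we have
$$A-\id=n\int v\otimes\zeta\,dv,\qquad\zeta=\int(\nh u-v)\kappa\,dt.$$
The first inequality in \eqref{cone} gives $\tr(A-\id)\geq(1-t_1^2)\sigma\geq\sigma/13$. The second one and the Cauchy--Schwarz inequality give $|\zeta|\leq\sqrt H/10+20H$. Split $\zeta=\zeta_1+\zeta_2$ with $|\zeta_1|\leq\sqrt H/10$ and $|\zeta_2|\leq20H$. By Bessel's inequality, $\zeta_1$ contributes at most $(n\int|\zeta_1|^2dv)^{1/2}\leq\sqrt\sigma/10$ to $|A-\id|$. By the triangle inequality, $\zeta_2$ contributes at most $20\sigma$.

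(3). By \eqref{ubound}, $\int_{-t_1}^{t_1}E\,dt\leq C$. Using $\int\kappa'\,dt=0$, \eqref{cone} and $|\kappa'|\leq C\sqrt\kappa$, we get
$$|a|\leq\frac{\sqrt n}\cI\iint|\nh u-v|\,|\kappa'|\,dt\,dv\leq C\sqrt n\Big(\iint E\kappa\,dt\,dv\Big)^{1/2}\Big(\iint(1+E)\,dt\,dv\Big)^{1/2}\leq C\sqrt\sigma.\qedhere$$
\end{proof}

These conditions on $(A,L,a,l)$ are convex and depend continuously on $(x,p)$, so Lemma \ref{chain} applies to them. By \eqref{logdet}, condition (2) implies
\begin{equation}\label{detA}
|A-\id|\leq\tfrac12\quad\text{and}\quad\det A\geq\exp(\sigma/20)\qquad\text{if }\sigma\leq10^{-6}.
\end{equation}
Where $\sigma$ is large, these bounds do not make $A$ invertible. The next lemma crosses such places using only the excess at the two endpoints.

\begin{lem}\label{coarse}
Fix $p$, and let $\gamma$ be a unit speed geodesic from $x_0$ to $x_1$, where $\rho(x_i,p)<R$. Then
$$\la V(x_1,p),\dot\gamma\ra-\la V(x_0,p),\dot\gamma\ra\geq-Cn^{-2/5}\big(\sigma(x_0,p)+\sigma(x_1,p)\big)-Cn\exp(-n^{1/5}/2).$$
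\end{lem}
\begin{proof}
For $t\leq t_0$ we have $\int_{-t_1}^t\kappa\leq C\kappa(t)$, because $\kappa$ increases on $[-t_1,0]$ and is bounded below on $[0,t_0]$. Hence, for fixed $(x,v,p)$,
$$u|_{t=t_0}-\bar u\leq\int_{-t_1}^{t_0}\Big(\int_{-t_1}^t\kappa\Big)E\,dt\leq CH,$$
and in the same way $\bar u-u|_{t=-t_0}\leq CH$.

Identify $S_{x_0}M$ and $S_{x_1}M$ by parallel transport, and use the index $i$ for values at $x_i$. Apply Lemma \ref{nested} to $\gamma$ if $\la v,\dot\gamma\ra\geq0$, and to the reversed geodesic otherwise. In both cases
$$(\bar u_1-\bar u_0)\la v,\dot\gamma\ra\geq-C\,|\la v,\dot\gamma\ra|\,(H_0+H_1).$$
Multiply by $n$ and integrate. The set $\{|\la v,\dot\gamma\ra|\leq n^{-2/5}\}$ gives the first error term. Its complement has measure at most $2\exp(-n^{1/5}/2)$ by the standard bound for spherical caps, and $H_i\leq C$ by \eqref{ubound}. This gives the second term.
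\end{proof}

Fix an absolute constant $0<\alpha\leq1/4$ with $4\alpha^2C_1^2\leq1/20$, and put
$$\sigma_*=\frac{\pi\cI\sqrt n}{2\alpha(n-1)}\leq Cn^{-1/2}.$$
We take $n$ so large that $\sigma_*<10^{-6}$.

\begin{prop}\label{unique}
If $n$ is sufficiently large, then for each $p\in N$ there is at most one $x\in M$ with $V(x,p)=0$ and $\sigma(x,p)\leq\sigma_*$.
\end{prop}
\begin{proof}
Let $x_0\neq x_1$ be two such points, joined by a unit speed geodesic $\gamma:[0,\ell]\to M$. By Lemma \ref{bounded} and the convexity of $\rho$, we have $\rho<R$ along $\gamma$. By Lemmas \ref{derivatives}(3) and \ref{chain}, $\sqrt\sigma$ is $C\sqrt n$-Lipschitz along $\gamma$. So $\sigma\leq Cn^{-1/3}$ on $[0,\ell']$, where $\ell'=\min(\ell,n^{-2/3})$. For large $n$, \eqref{detA} applies on this interval and gives
$$\la V(\gamma(\ell'),p),\dot\gamma\ra\geq\ell'/2.$$
In particular $\ell'\neq\ell$, so $\ell'=n^{-2/3}$. Lemma \ref{coarse}, applied to $\gamma(\ell')$ and $x_1$, now gives
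$$\tfrac12n^{-2/3}\leq Cn^{-11/15}+Cn\exp(-n^{1/5}/2).$$
This is false for large $n$.
\end{proof}

\section{A compression trick}\label{s6}

Let $n$ be as in Proposition \ref{unique}. Let $G$ be the set of $p\in N$ for which $V(\cdot,p)$ has a zero with $\sigma<\sigma_*$, and call this zero $P(p)$. By Lemma \ref{implicit} and \eqref{detA}, $G$ is open and $P$ is locally Lipschitz. By \eqref{ubound}, $G\supset\del N$ and $P$ is the identity on $\del N$. We regard $\sigma$ and $h$ as functions on $G$ by evaluating them at $(P(p),p)$.

The set $P(G)$ is bounded by Lemma \ref{bounded}. If $p_j\in G$ converge to $p\notin G$, then every limit point of $P(p_j)$ is a zero of $V(\cdot,p)$, whose excess cannot be less than $\sigma_*$. Hence
\begin{equation}\label{edge}
\sigma(p_j)\to\sigma_*.
\end{equation}

Fix $o\in M$ and let $J(r,\omega)$ be the volume density in polar coordinates about $o$. The vector field
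$$Y=\frac1{J(r,\omega)}\Big(\int_0^rJ(r',\omega)\,dr'\Big)\del_r$$
is a smooth positive multiple of $r\del_r$ and has divergence $1$. Since $\del_rJ\geq(n-1)J$, it satisfies $|Y|\leq1/(n-1)$. Its flow $\psi_\tau$ has Jacobian $e^\tau$, and $\psi_\tau\to o$ locally uniformly as $\tau\to-\infty$. On $G$ put
$$\vartheta=\alpha(n-1)h=\frac{\pi\sigma}{2\sigma_*}\in[0,\pi/2),\qquad\chi=\cos\vartheta,$$
and define
$$F(p)=\psi_{\log\chi(p)}(P(p))\ \text{ for }p\in G,\qquad F(p)=o\ \text{ for }p\notin G.$$

\begin{prop}\label{jac}
$\Jac F\leq\exp(-\sigma/40)$ almost everywhere on $G$.
\end{prop}
\begin{proof}
Apply Lemma \ref{chain} to $(V,h)$ and the map $p\mapsto(P(p),p)$. For almost every $p$ we get $(A,L,a,l)$ satisfying the conclusions of Lemma \ref{derivatives}, with
$$A\,dP=-L,\qquad dh=a\circ dP+l.$$
Let $\chi'=-\alpha(n-1)\sin\vartheta$ be the derivative of $\chi$ with respect to $h$. Then
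$$\Jac F=\chi\,\Big|\det\Big(dP+\frac{\chi'}\chi\,Y\,dh\Big)\Big|=\frac\chi{\det A}\,\big|\det\big(\Pi\circ(-L,l)\big)\big|,$$
where $\Pi:T_{P(p)}M\oplus\RR\to T_{P(p)}M$ is given by
$$\Pi(w,\tau)=w+\frac{\chi'}\chi\big(a(A^{-1}w)+\tau\big)AY.$$
The map $(-L,l)$ has Jacobian at most $1$ by Lemma \ref{derivatives}(1). In an orthonormal basis whose first vector is parallel to $AY$, only the first row of $\Pi$ differs from that of $(w,\tau)\mapsto w$. This gives
$$\chi^2\det(\Pi\Pi^T)=\big(\chi+\chi'a(Y)\big)^2+\chi'^2|AY|^2.$$
We have $|\chi'||Y|\leq\alpha\sin\vartheta$ and $\|A\|\leq2$. By the Cauchy--Schwarz inequality and the choice of $\alpha$, the right hand side is at most
\begin{align*}
\big(\cos\vartheta+\alpha C_1\sqrt\sigma\sin\vartheta\big)^2+\tfrac14\sin^2\vartheta
&\leq(1+4\alpha^2C_1^2\sigma)\big(\cos^2\vartheta+\tfrac14\sin^2\vartheta\big)+\tfrac14\sin^2\vartheta\\
&\leq1+\sigma/20.
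\end{align*}
By \eqref{detA}, $(\Jac F)^2\leq(1+\sigma/20)\exp(-\sigma/10)\leq\exp(-\sigma/20)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} in case (a)]
The map $F$ is continuous by \eqref{edge}, and $\chi=1$ on $\del N$. This gives (1), and Proposition \ref{jac} gives (2). If $\Jac F=1$ almost everywhere on $G$, then $\sigma\equiv0$ on $G$. So $G$ is closed by \eqref{edge}, $F=P$, and $A=\id$. Thus $|dF|^2\leq n$ and $\Jac F=1$ almost everywhere, which forces $dF$ to be an isometry.
\end{proof}

\section{The construction near $\KK\mathbf H^m$}\label{s7}

We now prove case (b). Here $n=dm$ is fixed, and the constants $c,C>0$ may depend on $n$ but on nothing else. We use three standard facts about a tangent space of $\KK\mathbf H^m$ (see \cite{BCG,Ruan}).
\begin{enumerate}
\item[(i).] For fixed $\xi$, the vector field $v\mapsto U_0(v)\xi$ on the unit sphere has divergence $-(n+d-2)\la v,\xi\ra$. This is the derivative in $x$ of the formula $e^{-(n+d-2)b_s(x)}$ for the density of the visual measure.
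\item[(ii).] $|\pi_vw|=|\pi_wv|$ for unit vectors $v,w$. This is a symmetry of the curvature tensor, since the Jacobi operator is $-(\id+3\pi_v-4\,v\otimes v)$.
\item[(iii).] The orthogonal complement of a sum of $\KK$-lines contains the $\KK$-line through each of its non-zero vectors.
\end{enumerate}
Put
$$\beta=n+d,\qquad a_0=e^{-2\beta\delta},\qquad R_0=3/a_0,\qquad O=\{(x,p):\rho(x,p)<R_0+\delta+1\}.$$
Let $\phi(x,s,p)=b_s(x)-T_pb_s$. It does not depend on the normalization of $b_s$, and $|\phi|\leq d_M(x,c_p)+\delta$.

\begin{lem}\label{holder}
Let $(x,p)\in O$, and let $\theta$ be the angle at $x$ between $s,s'\in\del_\infty M$. Then $|\phi(x,s,p)-\phi(x,s',p)|\leq C\theta^{1/3}$.
\end{lem}
\begin{proof}
We may assume that $\theta>0$ is small. Let $\gamma,\gamma'$ be the rays from $x$ to $s,s'$, and normalize $b_s(x)=b_{s'}(x)=0$. Choose $z$ with $T_pb_s=b_s(z)-\Phi_p(z)$. Since $T_pb_s\geq-C$ and $\Phi_p(z)\geq d_M(x,z)-C$, we have $d_M(x,z)\leq b_s(z)+C$.

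The function $y(t)=\varphi_z(\gamma'(t))$ satisfies $y''\geq y$ and $y(t)/\sinh t\to e^{b_{s'}(z)}$. By the maximum principle, $y(t)\leq y(0)e^{-t}+e^{b_{s'}(z)}\sinh t$. On the other hand $d_M(\gamma(t),\gamma'(t))\leq\theta e^{4t}$, so $d_M(z,\gamma'(t))\geq t+b_s(z)-\theta e^{4t}$. Combining these inequalities, we get
$$e^{b_{s'}(z)-b_s(z)}\geq\exp(-\theta e^{4t})-Ce^{-2t}.$$
Taking $e^{-6t}=\theta$ gives $T_pb_{s'}\geq T_pb_s-C\theta^{1/3}$. Now exchange $s$ and $s'$.
\end{proof}

Let $\eta>0$ be small, depending only on $n$, and assume that $M$ is $\eta$-close to $\KK\mathbf H^m$. Define
$$u(x,v,p)=\max_s\Big(\phi(x,s,p)+\frac1\eta\log\la\nabla b_s(x),v\ra\Big),$$
the maximum being over those $s$ for which the inner product is positive. This replaces the function $u$ of the previous sections. It is locally Lipschitz and $1$-Lipschitz in $p$, and $|u|\leq d_M(x,c_p)+\delta$.

Since $U$ is continuous, the identifications of the spaces $T_xM$ with the model can locally be chosen continuously in $x$. We use such a local choice to define $U_0$ and $\pi_v$. It will never be differentiated.

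\begin{lem}\label{error}
Let $\cE=\nh u+U_0(v)\nv u-v$. Almost everywhere over $O$ we have $|\cE|^2\leq\varepsilon\la\cE,v\ra$, where $\varepsilon=C\eta^{1/5}$. In particular $|\cE|\leq\varepsilon$.
\end{lem}
\begin{proof}
Let $s$ attain the maximum, let $\nu=\nabla b_s(x)$, and let $\theta$ be the angle between $\nu$ and $v$. Compare $s$ with the point $s'$ for which $\nabla b_{s'}(x)=v$. By Lemma \ref{holder},
$$\frac{\theta^2}{2\eta}\leq-\frac1\eta\log\cos\theta\leq C\theta^{1/3},$$
so $\theta^2/\eta\leq C\eta^{1/5}$. At a point of differentiability,
$$\nh u=\nu+\frac{U(\nu)v}{\eta\cos\theta},\qquad\nv u=\frac{\nu-(\cos\theta)v}{\eta\cos\theta}.$$
Since $U(\nu)\nu=0$ and $U_0(v)v=0$, it follows that
$$\cE=\nu-v+\frac{(U(\nu)-U_0(v))(v-\nu)}{\eta\cos\theta}.$$
As $\|U(\nu)-U_0(v)\|\leq\eta+C\theta$, we get $|\cE|^2\leq C(\eta+\theta^2/\eta)\,\theta^2/\eta$. On the other hand,
$$\la\cE,v\ra=\la\nh u,v\ra-1\geq\cos\theta-1+\frac{\sin^2\theta}\eta\geq\frac{\theta^2}{2\eta}.\qedhere$$
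\end{proof}

Put
$$V=\int e^{\beta u}\,v\,dv,\qquad Z=\int e^{\beta u}\,dv,\qquad d\lambda=Z^{-1}e^{\beta u}\,dv,$$
$$Q=\int v\otimes v\,d\lambda,\qquad\widehat Q=\int\pi_v\,d\lambda,\qquad B=\beta\int v\otimes\cE\,d\lambda.$$
Substitute $\nh u=v-U_0(v)\nv u+\cE$ in the derivatives of $V$ and $Z$, and integrate the middle term by parts using (i). Since $\beta-(n+d-2)=2$, we obtain, almost everywhere on $O$,
\begin{equation}\label{dxV}
\nabla_xV=Z(\id+\widehat Q+B),\qquad|\nabla_xZ-2V|\leq\beta\varepsilon Z,\qquad|B|\leq\beta\varepsilon,\qquad|B|^2\leq\beta\varepsilon\tr B.
\end{equation}
The components of $Q^{-1/2}v$ are orthonormal in $L^2(\lambda)$, so Bessel's inequality gives
\begin{equation}\label{dpV}
d_pV=\beta Z\,Q^{1/2}S,\qquad|S|\leq1.
\end{equation}
The quantities $V,Z,Q,\widehat Q$ are continuous, and the conditions \eqref{dxV} and \eqref{dpV} on the derivatives of $(V,Z)$ are convex. So Lemma \ref{chain} applies.

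\begin{lem}\label{existence}
For small $\eta$ and every $p\in N$, there is a unique $x=P(p)$ with $(x,p)\in O$ and $V(x,p)=0$. The map $P$ is Lipschitz and is the identity on $\del N$.
\end{lem}
\begin{proof}
Let $\gamma$ be a unit speed ray from $c_p$ and put $y=\la V,\dot\gamma\ra/Z$. At $c_p$ we have $|u|\leq\delta$, so $d\lambda\geq a_0\,dv$ and $|y(0)|\leq1-a_0$. Since $\la\widehat Q\dot\gamma,\dot\gamma\ra\geq\la Q\dot\gamma,\dot\gamma\ra\geq y^2$, \eqref{dxV} gives
$$y'\geq1-y^2-2\beta\varepsilon\quad\text{on }[0,R_0].$$
If $2\beta\varepsilon\leq a_0/2$, then $y'\geq a_0/2$ whenever $|y|\leq1-a_0$, and so $y(R_0)>0$. Thus $V(\cdot,p)$ points outward on the sphere of radius $R_0$ about $c_p$ and has a zero inside it.

The zero is unique because the slices of $O$ are convex and $\la\nabla_\xi V,\xi\ra\geq Z|\xi|^2/2$. Lemma \ref{implicit} shows that $P$ is Lipschitz. If $x=p\in\del N$, then $\phi\equiv0$, so $u\equiv0$ and $V=0$.
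\end{proof}

\begin{proof}[Proof of Proposition \ref{key} in case (b)]
Take $G=N$, $F=P$ and $\epsilon(n)=\eta$. By Lemma \ref{chain}, almost everywhere
$$dP=-\beta(\id+\widehat Q+B)^{-1}Q^{1/2}S,$$
with $B$ and $S$ as in \eqref{dxV} and \eqref{dpV}.

We first recall the determinant estimate of the symmetric case, which is due to \cite{BCG} and, in the Cayley case, to \cite{Ruan,Ruan2}. By (ii), for a unit vector $w$ in a $\KK$-line $\mathsf L$ we have $\la\widehat Qw,w\ra=\tr(Q|_{\mathsf L})$. So if $w$ maximizes this quadratic form, then all of $\mathsf L$ consists of eigenvectors of $\widehat Q$. By (iii) and induction, the tangent space is an orthogonal sum of $\KK$-lines $\mathsf L_1,\dots,\mathsf L_m$, and $\widehat Q$ acts on $\mathsf L_i$ as the scalar $z_i/m:=\tr(Q|_{\mathsf L_i})$. Here $z_i>0$ and $\sum z_i=m$. Hadamard's inequality and the inequality of the means give
$$\det Q\leq\prod_i(z_i/n)^d,\qquad|\det S|\leq n^{-n/2},\qquad\frac{m+z_i}{m+1}\geq z_i^{1/(m+1)}.$$
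Put $\Delta^2=\sum(z_i-1)^2$. Since $\beta/n=(m+1)/m$ and $m\geq2$, we get
$$\frac{\beta^n(\det Q)^{1/2}|\det S|}{\det(\id+\widehat Q)}\leq\prod_iz_i^{\,d\left(\frac12-\frac1{m+1}\right)}\leq e^{-c\Delta^2}.$$

Now we take $B$ into account. We have $|(\id+\widehat Q)^{-1}-\frac m{m+1}\id|\leq C\Delta$. So \eqref{logdet} and \eqref{dxV} give
\begin{align*}
\log\Jac P&\leq-c\Delta^2-\frac m{m+1}\tr B+C\Delta|B|+|B|^2\\
&\leq-c\Delta^2+C\Delta|B|-\Big(\frac2{3\beta\varepsilon}-1\Big)|B|^2.
\end{align*}
For small $\eta$ this quadratic form in $(\Delta,|B|)$ is negative definite, which proves (2). If $\Jac P=1$, then $\Delta=0$, $B=0$, and equality holds in the bounds for $\det Q$ and $\det S$. Hence $Q=\id/n$, and $dP=-\sqrt n\,S$ is an isometry. This proves (3).
\end{proof}

\end{document}
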